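\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{cite,microtype,hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}[lemma]{Observation}
\crefname{observation}{Observation}{Observations}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Counting Stamp Foldings and Meanders in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the number of ways to fold a strip of $n$ stamps, asked for by Lucas in 1891, can be computed exactly in time $2^{O(\sqrt n)}$. The same bound holds for the number of meanders. More generally, the flat foldings of any crease pattern on a strip of $n$ stamps can be counted in time $2^{O(\sqrt n\log n)}$. For general patterns this is nearly optimal: counting the flat foldings of an unlabeled strip is $\mathsf{\#P}$-complete, and under the exponential time hypothesis it cannot be done in time $2^{O(\sqrt n/\log^3 n)}$. We also prove that the stamp folding and meander numbers are within a factor $n^{O(\sqrt n)}$ of pure exponentials. It follows that their growth constants are computable.
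\end{abstract}

\section{Introduction}

In how many ways can a strip of $n$ stamps be folded into a stack one stamp wide? Lucas published this question in 1891, crediting it to Lemoine~\cite{Luc91}. Its version for closed curves asks for the number of \emph{meanders}, the ways in which a simple closed curve can cross a line $2n$ times. Both problems have been studied at length in combinatorics and statistical physics~\cite{Tou50,Koe68,Lun68,LZ93,DGG97,DGG00}, without producing a formula. All the previous algorithms that we know of take exponential time. They either list the objects one by one~\cite{Lun68,SL12} or sweep along the line with a transfer matrix. Jensen's transfer matrix algorithm, for instance, is observed to take roughly $2.5^n$ steps for meanders with $2n$ crossings~\cite{Jen00}.

The general complexity theory of origami says little about these problems. Eppstein~\cite{Epp24} showed that the flat foldings of a crease pattern can be counted in time $(p!)^{O(w)}$ times a polynomial, where $p$ is the \emph{ply} (the largest number of overlapping layers) and $w$ is the treewidth of a graph of cells of the folded pattern. He also proved that counting is $\mathsf{\#P}$-complete for a model made of many separately hinged flaps. A single strip has $w\le2$, but its ply can be $n$, and then the parameterized algorithm tries every order of the layers. It is easy to decide whether a strip folds flat~\cite{BH96}, and Abel et al.~\cite{ADDELU18} showed how to count its foldings in polynomial time when every crease is labeled as a mountain or a valley. This leaves the unlabeled case, which includes the question of Lucas. We prove the following:
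\begin{itemize}
\item The stamp folding numbers and meander numbers can be computed in time $2^{O(\sqrt n)}$. The flat foldings of any pattern on a strip of $n$ stamps, with any subset of its creases labeled, can be counted in time $2^{O(\sqrt n\log n)}$ (\cref{thm:main}). These are cases of a general algorithm for counting the ways of gluing colored polygons into a sphere (\cref{thm:tilings}).
\item Each of the two sequences is within a factor $n^{O(\sqrt n)}$ of the powers of its growth constant. Both constants can be computed to within $\varepsilon$ in time $(1/\varepsilon)^{O(1/\varepsilon)}$ (\cref{thm:growth}).
\item Counting the flat foldings of an unlabeled strip is $\mathsf{\#P}$-complete. Under the exponential time hypothesis, the exponent of our algorithm for general strips is optimal up to a polylogarithmic factor. Under the same hypothesis, counting requires time nearly exponential in the ply, even at treewidth two (\cref{thm:hard}).
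\end{itemize}
The lower bound concerns patterns given as input. It does not rule out a faster algorithm for the two classical sequences. Our upper bounds are asymptotic, and we have not tried to optimize the constants in their exponents.

\section{Preliminaries: Strips, stamps, and meanders}
\label{sec:prelim}

A \emph{strip pattern} is a row of $n$ unit squares, the \emph{stamps}, in which \emph{joint} $i$ connects stamps $i$ and $i+1$. Each joint is specified to be either flat or a crease. A crease may be labeled as a mountain or valley, or left unlabeled. Seen in cross-section, the folded strip starts out to the right and reverses direction at each crease. This places each stamp on a unit interval, its \emph{cell}, and each joint at an integer point. Patterns of parallel creases with arbitrary spacing can be put into this form, with quadratically many stamps, by replacing the folded coordinates of the creases and ends by their ranks.

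Draw a vertical line through the middle of each cell. These lines cut the plane into \emph{slabs}, and each joint belongs to one slab. A \emph{flat folding} is an ordering of the stamps of each cell along its line, such that the joints can be drawn as disjoint arcs within their slabs. The strip then becomes a simple curve, on which each crease is a left or right U-turn. A label prescribes which of these it must be. This definition is the specialization to strips of the uncrossed layerings of~\cite{Epp24}.

When all joints are unlabeled creases there is only one cell. A flat folding is then a permutation $p$, giving the position $p(i)$ of each stamp, in which no two pairs $\{p(i),p(i+1)\}$ and $\{p(j),p(j+1)\}$ with $i\equiv j\pmod2$ interleave. We call such a permutation a \emph{stamp folding}, and write $S_n$ for the number of them: $1,2,6,16,50,\dots$. The \emph{meander number} $M_n$ counts simple closed curves that cross a directed line $2n$ times, up to homeomorphisms that preserve the line, its direction, and its two sides: $1,2,8,42,262,\dots$.

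\begin{lemma}
\label{lem:pleat}
The flat foldings of a strip pattern are in bijection with the stamp foldings $p$ in which each $p(i)$ lies in a prescribed interval and, for each labeled crease $i$, the difference $p(i+1)-p(i)$ has a prescribed sign.
\end{lemma}

\begin{proof}
List the stamps of the first cell from bottom to top, then those of the second from top to bottom, and so on. Each cell occupies a known interval of positions. The stamps on the boundary of a slab appear in the list in their order around that slab, so its joints can be drawn disjointly exactly when no two interleave. Two different slabs of the same parity use disjoint intervals of the list, and consecutive joints lie in slabs of opposite parity. Thus the orders form a flat folding of the unlabeled pattern exactly when the list is a stamp folding. A label specifies which of the two stamps at a crease is above the other.
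\end{proof}

\section{Subexponential complexity}
\label{sec:alg}

A folded strip and its vertical line form a planar graph, which has separators of size $O(\sqrt n)$. But this graph is the object being counted, so we cannot compute a decomposition of it in advance. Guessing separators would count each folding once for each of its decompositions. We need a rule that gives each folding exactly one decomposition, and that can be enforced with only $O(\sqrt n)$ bits of information about each piece.

Marx and Miltzow~\cite{MM16} overcame a similar difficulty in counting triangulations of a point set, using the layering method of Baker~\cite{Bak94}. Subexponential counting algorithms are also known for self-avoiding walks in the square lattice~\cite{Zba19} and for patterns in a given planar graph~\cite{Ned20}. We also use layering, but we have no fixed point set or host graph. We combine it with Tutte's method of exposing an unknown map edge by edge~\cite{Tut68}, and with cuts along leftmost shortest paths, as in the slice decompositions of Bouttier and Guitter~\cite{BG12}.

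\subsection{Tilings of the sphere}

A \emph{map} is a connected graph embedded in the oriented sphere, considered up to orientation-preserving homeomorphism. Loops and parallel edges are allowed. It is \emph{rooted} if one directed edge is distinguished.

A \emph{tile system} has $c$ colors, each with a \emph{mate} (possibly itself), where each pair of mates is designated as red or blue. It also has a list of \emph{tiles}, cyclic sequences of at most four colors. A \emph{tiling} is a rooted map with a color on each side of each edge, such that the two colors of an edge are mates and the colors counterclockwise around each face form a tile. Its \emph{red components} are the classes of faces that can be reached from each other by crossing red edges. Its \emph{blue components} are defined in the same way.

\begin{lemma}
\label{lem:encode}
Computing $S_n$ or $M_n$ reduces to counting tilings with $O(n)$ edges, one red component, and one blue component, in a system with two colors. Counting the flat foldings of a strip pattern reduces to the same problem with $O(n^3)$ colors.
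\end{lemma}

\begin{proof}
Assume $n\ge3$. Use two self-mated colors, $R$ (red) and $B$ (blue), and the tiles $RBRB$ and $RBB$. Consider the dual graph of a tiling with one component of each kind. Its blue edges form a Hamiltonian cycle. Its red edges form a Hamiltonian cycle or path, which crosses the blue cycle at each vertex other than an end of the path. The red edges form a cycle exactly when the total number of edges is even.

Rooting at a blue edge amounts to directing the blue cycle and placing a point at infinity on it. So the blue-rooted tilings with $4n$ edges are the meanders with $2n$ crossings. A blue-rooted tiling with $2n-1$ edges, together with one of the two ends of its red path, is the same as a stamp folding together with one of the two sides of the line for its first joint. Hence there are $S_n$ of these tilings. In both cases the fraction of tilings that are blue-rooted equals the fraction of edges that are blue, which is known.

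For a strip pattern, we apply \cref{lem:pleat} and record the permutation in the colors. Use a pair of distinct blue mates for each $q\in\mathbb Z/n$, to connect positions $q$ and $q+1$. Use a pair of distinct red mates for each triple $(i,q,q')$ such that the constraints allow $p(i)=q$ and $p(i+1)=q'$. A tile for stamp $i$ at position $q$ has the following sides in order: a side toward position $q-1$, a side for the odd-numbered joint of the stamp, a side toward position $q+1$, and a side for its even-numbered joint. The end stamps omit their missing joints. The red colors must agree that $p(i)=q$. In each pair of mates, one is used on the side leading forward and the other on the side leading back.

A tiling with one red component has exactly one tile for each stamp, and therefore exactly one for each position. Thus each permitted stamp folding corresponds to exactly $2(2n-1)$ tilings, one for each choice of root.
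\end{proof}

\subsection{Thin levels}

Let $G$ be a tiling with $m$ edges. The \emph{depth} of a vertex is its distance from the tail of the root edge, and the \emph{level} of an edge is the larger depth of its endpoints. Let $K=2^k$ satisfy $\sqrt m\le K<2\sqrt m$. Some residue class of levels modulo $K$ contains at most $\sqrt m$ edges. To single out one such class without recording the sizes of all of them, we choose it one bit at a time.

Start with the single class modulo $1$. For $i=1,\dots,k$, split the current class into two classes modulo $2^i$ and keep the one with fewer edges, breaking ties toward the smaller residue. Call the final residue \emph{selected}. Let $m_i(r)$ be the number of edges with level congruent to $r$ modulo $2^i$.

\begin{observation}
\label{obs:select}
Every tiling has exactly one selected residue $r$, and $m_k(r)\le\sqrt m$ for this residue. Whether a given $r$ is selected is determined by $r$ and the numbers $m_0(r),\dots,m_k(r)$.
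\end{observation}

Let $G_J$ be the submap of $G$ induced by the vertices of depth at most $J$. It is connected, so its faces are disks.

\begin{lemma}
\label{lem:faces}
If a face of $G_J$ is not a face of $G$, then all of its sides have level $J$. In particular, if $J$ is congruent to the selected residue, every face of $G_J$ has at most $4\sqrt m$ sides.
\end{lemma}

\begin{proof}
Let $e$ be a side of such a face. The face of $G$ on that side of $e$ is not a face of $G_J$, so it has a vertex of depth greater than $J$. Because it has at most four sides, this vertex is adjacent to an endpoint of $e$. That endpoint has depth $J$. For the second statement, each face has either at most four sides or at most $2m_k(r)$ sides.
\end{proof}

\subsection{Holes and fillings}

Fix a residue $r$. The subproblems of our algorithm describe regions of the sphere that have not yet been exposed. A \emph{hole} is a topological polygon, with sides $e_1,\dots,e_b$ in counterclockwise order ($b\ge1$), together with the following data:
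\begin{itemize}
\item Each side has a color.
\item Each corner has a nonnegative integer depth and a set of \emph{forbidden changes}, a subset of $\{-1,0,1\}$.
\item There is a \emph{ceiling} $J\equiv r\pmod K$, at least as large as the depth of every corner. An edge is \emph{visible} if its level is at most $J$.
\item There is an index $a$ with $1\le a\le b$. The walk $e_1,\dots,e_a$ is the \emph{front}, the walk $e_{a+1},\dots,e_b$ is the \emph{back}, and the corner after $e_a$ is \emph{active}. For $i<a$, the corner after $e_i$ must forbid every change of depth that would give a visible edge.
\end{itemize}
A \emph{filling} is a subdivision of the hole into tiles, with no new vertices on its boundary, in which each interior vertex is given a positive depth. The tiles must agree with the colors of the sides of the hole, and must have mated colors along interior edges. The depths must satisfy three conditions:
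\begin{itemize}
\item Depth changes by at most one along each interior edge.
\item Each interior vertex has a neighbor of smaller depth.
\item No interior edge leaves a corner with a change of depth forbidden at that corner.
\end{itemize}
A filling is \emph{trivial} if it has no interior edges. There is one trivial filling if the hole is itself a tile, and none otherwise.

Cutting a tiling along its root edge produces a two-sided hole with depths $0$ and $1$ or, if the root is a loop, two one-sided holes with depth $0$. We give these \emph{initial holes} no forbidden changes, index $a=1$, and the ceiling in $\{1,\dots,K\}$ that is congruent to $r$. When their fillings are glued back along the root edge, the first two conditions force each depth to equal the distance from the tail of the root. So fillings of the initial holes correspond bijectively to tilings.

We decompose a nontrivial filling by the following rule. Sweep through the active corner, starting from $e_a$, until reaching a visible interior edge $f$.
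\begin{enumerate}
\item If there is no such edge, forbid visible edges at the active corner. If $a<b$, increase $a$ by one. If $a=b$, increase the ceiling by $K$ and reset $a$ to $1$.
\item If $f$ leads to an interior vertex of greater depth, slit the filling along $f$. This adds two sides to the hole. The first is appended to the front, and the second is prepended to the back.
\item Otherwise, follow $f$. At each interior vertex reached, continue along the leftmost edge that leads to a smaller depth, until arriving at a corner of the hole. Depths decrease strictly after $f$, so no interior vertex repeats. The edge $f$ is not retraced, because we are not in case~2. All edges of this path are visible, so it cannot end at the corner after $e_i$ for $i<a$. Cut along the path to obtain two holes. The one on the left has front $e_1,\dots,e_a,f$. The front of the one on the right is the reversal of $f$.
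\end{enumerate}
In cases 2 and 3 the ceiling is unchanged, and the parts of a divided corner inherit its forbidden changes. We also record the choices that the rule has made. The corner between $e_a$ and $f$ forbids visible edges. In case~3, each corner on the left of an interior vertex of the path forbids the change $-1$.

The \emph{outcome} of this step consists of its case, the colors and depths along the cut, and the corner at which the cut ends. It determines the new hole or holes. An outcome is \emph{admissible} if its cut has the form described in its case and respects the depth conditions, including the forbidden changes at its ends.

\begin{lemma}
\label{lem:bijection}
For each admissible outcome in case~2 or~3, cutting is a bijection from the fillings with that outcome to the choices of one filling for each new hole. The fillings in case~1 are exactly the nontrivial fillings of the new hole.
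\end{lemma}

\begin{proof}
Case~1 is immediate. In the other cases, cutting produces fillings of the new holes, and gluing reverses it. Conversely, glue together arbitrary fillings of the new holes. The vertices that become interior have neighbors of smaller depth along the cut. The original forbidden changes are respected by the cut, by admissibility, and by all other edges, by inheritance. So the result is a filling. The recorded prohibitions ensure that $f$ is its first visible edge at the active corner, and that each later edge of the cut is the leftmost descending one. Therefore the rule gives it the specified outcome.
\end{proof}

Repeating this step until all fillings are trivial gives each tiling a unique decomposition, for each $r$. Call a hole \emph{small} if it has at most $12\sqrt m$ sides and its ceiling is at most $m+K$.

\begin{lemma}
\label{lem:small}
If $r$ is the selected residue of a tiling $G$ with $m$ edges, then every hole in its decomposition is small.
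\end{lemma}

\begin{proof}
Consider a hole with ceiling $J$. Its sides are sides of edges of $G_J$, and no edge of $G_J$ lies between consecutive sides of its front. The front is therefore part of the boundary of one face of $G_J$, and has at most $4\sqrt m$ sides by \cref{lem:faces}.

When the ceiling is raised from $J-K$ to $J$, the hole is a whole face of $G_{J-K}$, with a nontrivial filling. Its sides all have level $J-K$, and its interior vertices have depth greater than $J-K$. In particular $J\le m+K$, and all depths in the holes with ceiling $J$ lie between $J-K-1$ and $J$ at the corners. These bounds also hold for the initial ceiling.

We claim that the back always consists of three walks, any of which may be empty: a strictly descending walk, then a walk along sides of level $J-K$, then a strictly ascending walk. This holds initially, and just after the ceiling is raised. The property is preserved by taking a prefix or suffix, by prepending a descending walk, and by appending an ascending walk. These are the only changes that the rule makes:
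\begin{itemize}
\item Case~1, with $a<b$, takes a suffix.
\item Case~2 prepends one descending side.
\item In case~3, let $Q$ be the descending part of the path after $f$. The back of the left hole is $Q$ followed by a suffix of the old back. The back of the right hole is a prefix of the old back followed by the reversal of $Q$.
\end{itemize}
This proves the claim. By \cref{obs:select}, the back has at most $2(K+1)+2\sqrt m\le8\sqrt m$ sides.
\end{proof}

\subsection{The algorithm}

The \emph{type} of a filling consists of the following information:
\begin{itemize}
\item For $i=0,\dots,k$, the number of interior edges with level congruent to $r$ modulo $2^i$.
\item The partition of the red sides of the hole according to the red components of the filling that they bound, and the number of red components that bound no red side of the hole.
\item The same information for blue.
\end{itemize}
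Different red components occupy disjoint connected regions of a disk, so the red partition is noncrossing. The same holds for the blue partition. For a hole with $b$ sides there are at most $4^b$ noncrossing partitions of each kind. Thus the fillings of a small hole with at most $m$ interior edges have at most
\[
(m+2)^{k+3}\,16^{12\sqrt m}=2^{O(\sqrt m)}
\]
types. The type of a filling can be computed from its outcome and the types of its parts. To do so, add the counts, include the edges of the cut, merge blocks across those edges, and count the merged blocks that no longer contain a side.

\begin{theorem}
\label{thm:tilings}
For a tile system with $c$ colors, the tilings with $m$ edges and given numbers of red and blue components can be counted in time $(2c)^{O(\sqrt m)}$.
\end{theorem}

\begin{proof}
For each residue $r$ we build a table, indexed by a small hole and a type with at most $m$ interior edges. Each entry counts the fillings of that hole and type whose decompositions use only small holes.

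Entries for trivial fillings are found from the list of tiles. By \cref{lem:bijection}, every other entry is a sum of products of one or two entries. The sum ranges over admissible outcomes that produce only small holes, and over types for those holes that combine to the given type. Cases 2 and 3 reduce the number of interior edges. Case~1 preserves this number and increases $(J,a)$ lexicographically. So the entries can be evaluated without circularity.

The color of the root edge and the types of the fillings of the initial holes determine the number of edges of the tiling and its numbers of components. By \cref{obs:select}, they also determine whether $r$ is selected. We add the entries (or products of two entries, for a root loop) for which these numbers are as required and $r$ is selected, and then sum over $r$. Every tiling is eligible for exactly one $r$, and by \cref{lem:small} the table for that $r$ includes it. Therefore every tiling is counted exactly once.

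The depths around a hole can be specified by one depth and a sequence of changes in $\{-1,0,1\}$. Hence there are $(2c)^{O(\sqrt m)}$ small holes to consider. A cut that produces small holes has $O(\sqrt m)$ edges, so the same bound applies to the number of outcomes. There are $2^{O(\sqrt m)}$ pairs of types, and all entries have $O(m\log 2c)$ bits. Multiplying these bounds gives the stated time.
\end{proof}

Our main result now follows from \cref{lem:encode} and \cref{thm:tilings}.

\begin{theorem}
\label{thm:main}
The numbers $S_n$ and $M_n$ can be computed deterministically in time $2^{O(\sqrt n)}$. The flat foldings of a strip pattern with $n$ stamps, with any subset of its creases labeled, can be counted in time $2^{O(\sqrt n\log n)}$.
\end{theorem}

The recurrence has no subtractions. By choosing its terms with probability proportional to their values, we can also generate a uniformly random folding or meander within the same expected time.

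\section{Growth constants}
\label{sec:growth}

Both sequences are at most exponential, because each object is determined by two noncrossing matchings and a starting point. It is well known that $M_{a+b}\ge M_aM_b$, so that $\rho=\lim M_n^{1/n}$ exists and $M_n\le\rho^n$~\cite{LZ93,AP05}. For stamps, the interleaving condition depends only on the cyclic order of the positions, so $T_n=S_n/n$ counts the foldings with the first stamp on top. Replacing the last stamp of one such folding by the whole stack of another gives $T_{a+b-1}\ge T_aT_b$. Therefore $\mu=\lim S_n^{1/n}$ exists and $S_n\le n\mu^{n-1}$.

These inequalities give lower bounds that converge to the two constants, but they do not say how quickly. Albert and Paterson~\cite{AP05} proved that $11.380\le\rho\le12.901$. Di Francesco, Golinelli, and Guitter~\cite{DGG00} predict that the sequences differ from pure exponentials by powers of $n$. We prove a weaker estimate, analogous to that of Hammersley and Welsh for self-avoiding walks~\cite{HW62}, which is enough to compute the constants to any precision.

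We treat the two sequences together. Either let $x_n=S_n$ and $\lambda=\mu$, or restrict all indices to be even and let $x_n=M_{n/2}$ and $\lambda=\sqrt\rho$. As in \cref{lem:encode}, $x_n$ counts rooted pictures on the sphere in which a simple closed blue curve is crossed $n$ times by a simple red curve. The red curve is an arc for stamps and is closed for meanders.

\begin{lemma}
\label{lem:split}
For all sufficiently large $n$ there are $a,b\ge n/3$, with $n\le a+b\le n+O(\sqrt n)$, such that $x_n\le n^{O(\sqrt n)}x_ax_b$.
\end{lemma}

\begin{proof}
We use Miller's separator theorem~\cite{Mil86}: if a simple triangulation of the sphere has $N$ vertices and nonnegative face weights, each at most $2/3$ and summing to one, then some simple cycle of length $O(\sqrt N)$ has weight at most $2/3$ on each side. Apply it to the second barycentric subdivision of the tiling for a picture. Perturb the curves so that the crossings lie inside distinct triangles and each edge meets the curves $O(1)$ times, and give these triangles equal weights. We obtain a simple closed curve $\gamma$ that meets the picture $O(\sqrt n)$ times and has at least $n/3$ crossings on each side.

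Let $\Delta$ be either disk bounded by $\gamma$. We complete the part of the picture in $\Delta$ to a new picture. Shade one side of the blue curve. The shaded part of $\Delta$ is a union of disks, each meeting $\gamma$ in one or more intervals. View the complement of $\Delta$ as a round disk, and place a smaller shaded disk $D$ at its center. Join each shaded disk in $\Delta$ to $D$ by a radial band over one of its intervals, and extend it just beyond $\gamma$ at its other intervals. The result is a single shaded disk, whose boundary is the new blue curve.

Shrink the part of the red curve outside $\Delta$ into $D$, keeping it attached to $\gamma$ by radial segments. It is still a simple curve, and each radial segment crosses the new blue curve at most twice. So the completed picture has only $O(\sqrt n)$ crossings outside $\Delta$.

Doing this for both disks, and choosing roots arbitrarily, gives two pictures whose sizes $a$ and $b$ are as stated. The original can be recovered from these pictures, the route of $\gamma$ through each from a common starting point, and the location of its root. Each intersection on a route is specified by an edge, a direction, and its rank along that edge. This information has $n^{O(\sqrt n)}$ possible values. Choose the pair $(a,b)$ that maximizes $x_ax_b$.
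\end{proof}

\begin{theorem}
\label{thm:growth}
The stamp folding and meander numbers satisfy
\[
n^{-O(\sqrt n)}\mu^n\le S_n\le n\mu^{n-1},
\qquad
n^{-O(\sqrt n)}\rho^n\le M_n\le\rho^n.
\]
The constants $\mu$ and $\rho$ can be computed to within $\varepsilon$ in time $(1/\varepsilon)^{O(1/\varepsilon)}$.
\end{theorem}

\begin{proof}
Let $y_n=\log(x_n/\lambda^n)$ and $\phi(n)=\sqrt n\log n$. \cref{lem:split} gives $y_n\le y_a+y_b+C\phi(n)$ for a constant $C$. When $n$ is large we have $a,b<n$ and $\phi(a)+\phi(b)\ge\frac65\phi(n)$. Consequently $z_n=y_n+5C\phi(n)$ satisfies $z_n\le z_a+z_b$.

Suppose, for some large $N$, that $z_a<0$ for every index $a\in[N/3,N]$. Then $z_a\le-\delta a$ on this range, for some $\delta>0$. By induction the same bound holds for all larger indices, which contradicts $z_n/n\to0$. So every such range contains an index $a$ with $y_a\ge-5C\phi(a)$.

Given a large $n$, choose such an $a$ in $[n/6,n/2]$. Let $b=n-a$ for meanders, or $b=n-a+1$ for stamps. The product inequalities at the start of this section give
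\[
y_n\ge y_a+y_b-O(\log n)\ge y_b-O(\phi(n)).
\]
Repeating with $b$ in place of $n$, and summing a geometric series, gives $y_n\ge-O(\phi(n))$. This proves the lower bounds.

It follows that $x_n^{1/n}$ is within $O(\log n/\sqrt n)$ of $\lambda$, with an effective constant. Choose $n$ with $\sqrt n=\Theta(\varepsilon^{-1}\log\varepsilon^{-1})$ and apply \cref{thm:main}.
\end{proof}

\section{Counting complexity and ETH-hardness}
\label{sec:hard}

An unlabeled strip always folds flat, so a reduction cannot rely on making it unfoldable. Instead we use short zigzags on neighboring layers, which can hook into each other only when they are folded in the same direction. The extra foldings that result simulate a two-dimensional spin system.

\subsection{Contacts}

Abel et al.~\cite{ADDELU18} showed that, once all creases are labeled, the spaces between the layers of a folding can be treated independently. We need a version of their principle, and include a short proof.

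Surround the cross-section of a folding with a rectangular frame, which meets each vertical line at a \emph{floor point} and a \emph{roof point}. The stamps divide each line into segments, its \emph{contacts}. More generally, a \emph{contact system} for a pattern specifies, in each cell, a matching from the floor point and the tops of the stamps to the roof point and the bottoms of the stamps. Its graph has vertices for the stamps, the two tips of the strip, and the floor and roof points. Its edges follow the strip, the frame, and the contacts. The cyclic order of edges at each vertex is determined by the pattern.

Suppose that every crease is labeled. To define the \emph{turn} of a face, measured in multiples of $\pi$, walk around it with the face on the left and add the following:
\begin{itemize}
\item $1/2$ for each corner at a stamp, floor point, or roof point, and $-1$ at a tip;
\item $+1$ or $-1$ along a crease, according as its label makes it a left or right turn in the direction of travel;
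\item $+1$ along each of the two frame edges that join floor to roof.
\end{itemize}

\begin{lemma}
\label{lem:contacts}
The flat foldings of a fully labeled strip pattern correspond bijectively to the contact systems whose graph, with its prescribed cyclic orders, is a map in which every face inside the frame has turn $2$.
\end{lemma}

\begin{proof}
A folding is determined by its contacts, and each of its bounded faces turns through $2\pi$. Conversely, take a contact system with the stated properties. Suppose that some contacts form a cycle. Consider the disk that it bounds on the side away from the frame. Let it have $F$ faces, $s$ interior stamps, $t$ tips, and $u$ stamps on its boundary. Euler's formula gives $2F=2+2s-t+u$. But when we add the turns of its faces, the creases cancel, giving $2F=2s-t+u$. So there is no such cycle.

The contacts of each cell therefore form one path from floor to roof, passing through each stamp of the cell from bottom to top. These paths are disjoint, and straightening them to vertical lines produces a flat folding of the unlabeled pattern.

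It remains to check the labels. The difference between the prescribed and actual turns of the directed edges is zero except on creases. It sums to zero around every face, and hence around every cycle. Each crease joins two stamps in one cell, so it lies on a cycle whose other edges are contacts. Its difference is therefore zero.
\end{proof}

Adding a contact across a disk splits it into two disks and adds two right-angled corners to each. This gives the following test.

\begin{observation}
\label{obs:balanced}
Subdivide a disk of turn $2$ by noncrossing contacts. All the resulting faces have turn $2$ if and only if every contact is \emph{balanced}, meaning that it cuts off a part of the disk's boundary with turn $1$.
\end{observation}

\subsection{Rows and crimps}

Consider an unlabeled strip that travels back and forth between coordinates $0$ and $X$, in $R$ trips that we call \emph{rows}. We describe every row from left to right, regardless of its direction along the strip. A row may have \emph{crimps} on disjoint closed integer intervals within $(0,X)$. At a crimp on $[a,b]$, the row advances to $b$, returns to $a$, and then advances again.

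In a flat folding, the rows are disjoint curves that span the folding. They have a vertical order $\pi$, which is a stamp folding of $R$ stamps. The two creases of a crimp must turn in opposite directions, for otherwise one of the longer segments beside the crimp would pass through one of its creases. The crimp is \emph{rising} if it turns left and then right, and \emph{falling} otherwise.

Suppose that a row with a crimp on $[a,b]$ is immediately below a row with a crimp on $[c,d]$. Call the two crimps \emph{hookable} if both are rising and $c\le a<d\le b$, or if both are falling and $a\le c<b\le d$.

\begin{lemma}
\label{lem:crimps}
Fix a stamp folding $\pi$ of the rows, and a choice of rising or falling for every crimp. The number of flat foldings with these data is $2^g$, where $g$ is the number of hookable pairs.
\end{lemma}

\begin{proof}
The data determine all labels, and all contacts in the first and last cells. These contacts bound a disk of turn $2$ between each two vertically adjacent rows. We regard the floor and roof as additional rows without crimps. By \cref{lem:contacts} and \cref{obs:balanced}, we may choose noncrossing balanced contacts independently in each disk.

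Consider the disk between a lower row $A$ and an upper row $B$. Give a stamp heading $h=1$ if it is on the backward part of a rising crimp, $h=-1$ if it is on the backward part of a falling crimp, and $h=0$ otherwise. A contact from $A$ to $B$ is balanced exactly when its headings are equal. A contact from a stamp to a later stamp of the same row is balanced exactly when the heading increases by one, in $A$, or decreases by one, in $B$.

Each backward stamp thus has exactly one possible partner in its own row. Call a cell \emph{plain} if its backward stamps use these partners, in which case its two remaining stamps are matched to each other. A cell must be plain unless both rows have crimps there, of the same kind. By symmetry suppose that these are rising crimps, on $[a,b]$ in $A$ and $[c,d]$ in $B$. Write $A_1,A_2,A_3$ and $B_1,B_2,B_3$ for their stamps in the cell, in order along the rows. The plain contacts are $A_1A_2$, $B_2B_3$, and $A_3B_1$. The only noncrossing alternative is $A_1B_1$, $A_2B_2$, and $A_3B_3$, and we call such a cell \emph{hooked}.

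A contact $A_1A_2$ encloses the first two stamps of every cell of the crimp to its right. So if one cell is hooked, all cells of $[a,b]$ to its left are hooked. Similarly, all cells of $[c,d]$ to its right are hooked. Crimps in the same row are separated by at least one cell. It follows that $c\le a<d\le b$, and that the whole overlap $[a,d]$ is hooked.

Conversely, hook the overlaps of any set of hookable pairs and leave the other cells plain. Within this disk, each crimp belongs to at most one hookable pair. The contacts within each row are nested in the ends of its crimps, and enclose no contact to the other row. The contacts between the rows occur in the same order along both: from left to right, except that each hooked overlap is traversed forward, backward, and forward again. So no contacts cross. Each hookable pair therefore contributes an independent factor of two.
\end{proof}

For a finite induced subgraph $\Gamma$ of the square grid, define
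\[
Z(\Gamma)=\sum_{\sigma}\ \prod_{uv\text{ horizontal}}H_{\sigma(u)\sigma(v)}\prod_{uv\text{ vertical}}V_{\sigma(u)\sigma(v)},
\qquad
H=\begin{pmatrix}2&1\\1&1\end{pmatrix},\quad
V=\begin{pmatrix}1&1\\1&2\end{pmatrix}.
\]
Here $\sigma$ ranges over assignments of a \emph{spin}, $0$ or $1$, to each vertex.

\begin{lemma}
\label{lem:spin}
If $\Gamma$ lies in an $L\times L$ grid, then $Z(\Gamma)$ can be computed in polynomial time from the numbers of flat foldings of $O(L)$ unlabeled strip patterns, each with $O(L^2\log^3L)$ stamps and ply $O(L)$.
\end{lemma}

\begin{proof}
Use $R=2L$ rows. For each vertex $(u,v)$ of $\Gamma$, with $1\le u,v\le L$, give row $u+v$ a crimp on $[2j,2j+3]$, where $j=u-v+L$. Let spin $0$ mean falling and spin $1$ mean rising. Crimps in consecutive rows overlap exactly when their vertices are adjacent. If the rows are stacked upward in numerical order, a horizontal edge gives a hookable pair when both spins are $0$, and a vertical edge does so when both are $1$. By \cref{lem:crimps} this order contributes $Z(\Gamma)$ foldings. By reflection, so does the reverse order.

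We remove the other orders by interpolation. Let $F_j$ count the foldings of this pattern in which exactly $j$ of the pairs of rows $(i,i+1)$ are vertically adjacent. Then $F_{R-1}=2Z(\Gamma)$.

Lengthen the rows, and reserve for each pair $(i,i+1)$ its own range of coordinates, in which all other rows are flat. A \emph{chain} in this range consists of $q$ crimps on intervals $[2j,2j+3]$ for consecutive values of $j$, placed alternately in the two rows. If the rows are not adjacent, the chain multiplies the number of foldings by $2^q$. If they are adjacent, it acts as a path whose edges alternate between $H$ and $V$. Expand the weight of each edge as one plus the indicator that its crimps are hookable. Consecutive indicators cannot both be one, so the chain contributes
\[
\sum_{Y}2^{\,q-2|Y|}=P_{q+1},
\]
where $Y$ ranges over the matchings of the path. Here $P_1=1$, $P_2=2$, and $P_{i+1}=2P_i+P_{i-1}$ are the Pell numbers.

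Choose a subset $I$ of the first $\lceil\log_2R\rceil$ odd primes. In every reserved range, place separate chains of length $\ell-1$ for each $\ell\in I$. Up to a known power of two, the resulting number of foldings is
\[
\sum_{j=0}^{R-1}F_j\,t_I^{\,j},
\qquad\text{where}\qquad
t_I=\prod_{\ell\in I}\frac{P_\ell}{2^{\ell-1}}.
\]
Because $\gcd(P_i,P_j)=P_{\gcd(i,j)}$, the numbers $P_\ell$ are odd and pairwise coprime. They exceed one, so the values $t_I$ are distinct. Any $R$ of them determine $F_{R-1}$. Each reserved range has width $O(\log^3R)$, and each row covers any cell at most three times. This gives the bounds on length and ply.
\end{proof}

\subsection{Conversion from independent sets}

The remaining step uses Valiant's interpolation method~\cite{Val79}. As in the work of Dell et al.~\cite{DHMTW14}, we keep the interpolating gadgets small in order to preserve exponential lower bounds.

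\begin{lemma}
\label{lem:independent}
Let $G$ be a graph with $N$ vertices and edges in total. Its number of independent sets of each size can be computed in polynomial time from polynomially many values $Z(\Gamma)$, where each $\Gamma$ lies in a grid of side $O(N\log N)$.
\end{lemma}

\begin{proof}
We first allow more general networks of spins. Their edges may carry other $2\times2$ matrices, and a node may carry a \emph{field} $\lambda$, which multiplies the weight of an assignment by $\lambda$ when that node has spin $1$. Write $D_\lambda=\mat100\lambda$. We ignore known nonzero scalar factors throughout.

Draw each vertex of $G$ as a horizontal wire, a path whose edges carry the identity matrix. Put a field $x$ on one node of each such wire. Draw each edge of $G$ as a vertical wire between two horizontal wires, with one of its edges carrying $E=\mat1110$. The total weight of this network is $\sum x^{|U|}$, summed over the independent sets $U$ of $G$. It suffices to evaluate this for $N+1$ values of $x$.

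A node joined to three others by the matrix $W=\mat111{-1}$ forces their spins to have even sum, once its own spin is summed out. Three of these constraints form the standard planar crossover~\cite{McC81}: given spins $s$ and $t$, form $z=s\oplus t$, and recover $s=z\oplus t$ and $t=z\oplus s$ on the opposite sides. Replace each crossing of wires by this gadget. After subdividing wires, we have a subgraph of a grid of side $O(N)$, with maximum degree three, whose edges carry the identity, $E$, or $W$.

Next, choose an integer $\ell=O(\log N)$, to be specified below, and let $s=2\ell+8$. Scale the drawing by $4s$, so that each edge becomes four \emph{links}, each a straight path of $s$ grid edges. Call the ends of the links \emph{terminals}. We use the original matrices $H$ and $V$ on the grid edges, and put fields only at terminals.

A horizontal link has matrix $T=H^s=\mat\alpha\beta\beta\gamma$, with positive entries and determinant one. A vertical link has matrix $\mat\gamma\beta\beta\alpha$, which is proportional to $D_{\alpha/\gamma}TD_{\alpha/\gamma}$. So fields at its ends make it act as $T$ also. Two links, with a field between them, have matrix
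\[
TD_\lambda T=\begin{pmatrix}\alpha^2+\lambda\beta^2&\beta(\alpha+\lambda\gamma)\\ \beta(\alpha+\lambda\gamma)&\beta^2+\lambda\gamma^2\end{pmatrix}.
\]
For $\lambda=-\alpha/\gamma$ this is diagonal and invertible, and a field at one end makes it proportional to the identity. For $\lambda=-\beta^2/\gamma^2$ only the lower right entry vanishes, and fields at both ends make it proportional to $E$. Finally, $D_{-1}ED_{-2}ED_{-1}=-W$. Thus four links can simulate any edge of our network. In total, the fields on the terminals take $O(1)$ different rational values.

It remains to remove the fields. Each terminal has an unused grid direction. Group the terminals into $O(1)$ classes according to their field and a chosen unused direction. If we replace the field of each class by a variable, the total weight becomes a polynomial of degree $O(N^2)$ in $O(1)$ variables. Choose $\ell$ so that $2^\ell$ is the least power of two exceeding this degree bound.

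Attach to each terminal a path that takes two steps in its unused direction and then follows a monotone staircase of $\ell$ steps, each in that direction or in a fixed perpendicular one. Use the same staircase throughout each class. By the choice of $s$, the whole graph is an induced subgraph of the grid.

Summing over the spins of an attached path produces a known field at its terminal. To calculate it, start with $\lambda=1$ at the far end, and apply
\[
\lambda\mapsto\frac{1+\lambda}{2+\lambda}
\qquad\text{or}\qquad
\lambda\mapsto\frac{1+2\lambda}{1+\lambda}
\]
for each horizontal or vertical edge, respectively. On the positive reals these maps are injective, with disjoint ranges $(\frac12,1)$ and $(1,2)$. So the $2^\ell$ staircases produce distinct fields. Choosing them independently for the classes evaluates our polynomial on a product set of size $N^{O(1)}$, large enough to determine it. We interpolate, and then substitute the required fields. All numbers in this calculation have polynomially many bits.
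\end{proof}

The exponential time hypothesis implies that the maximum size of an independent set, in a graph with $N$ vertices and edges, cannot be found in time $2^{o(N)}$~\cite{IPZ01}. Counting independent sets is $\mathsf{\#P}$-complete~\cite{PB83}. These facts give our lower bounds.

\begin{theorem}
\label{thm:hard}
Counting the flat foldings of an unlabeled strip pattern is $\mathsf{\#P}$-complete under Turing reductions. Under the exponential time hypothesis, for patterns with $n$ stamps and ply $p$, it cannot be done in time $2^{O(\sqrt n/\log^3n)}$, nor in time $2^{o(p/\log p)}n^{O(1)}$.
\end{theorem}

\begin{proof}
The problem is in $\mathsf{\#P}$, because the orders in the cells can be guessed and checked in polynomial time. \cref{lem:spin,lem:independent} reduce counting the independent sets of each size to polynomially many instances of the problem, with $n=O(N^2\log^5N)$ and $p=O(N\log N)$. This proves $\mathsf{\#P}$-hardness. On these instances both stated time bounds are $2^{o(N)}$, so either would contradict the exponential time hypothesis.
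\end{proof}

The cell adjacency graph of a strip, as defined in~\cite{Epp24}, consists of a path and one additional vertex for the exterior cell, so it has treewidth at most two. Under the exponential time hypothesis, the dependence on ply in the counting version of Eppstein's algorithm therefore cannot be reduced to $2^{o(p/\log p)}$, even for bounded treewidth.

\end{document}
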